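\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\step}[1]{\smallskip\noindent{\itshape\bfseries Step #1.}}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\init}{\mathrm{in}}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\opp}{\boldsymbol p}
\newcommand{\one}{\mathbf 1}
\newcommand{\fb}{\bar f}
\newcommand{\kb}{\bar\kappa}
\newcommand{\sfH}{\mathsf H}
\newcommand{\sfT}{\mathsf T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\Kr}{K^{\mathrm{reg}}_\tau}
\newcommand{\Ks}{K^{\mathrm{sing}}_\tau}
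\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}

\title[Semiclassical dynamics of heavy atoms]{Semiclassical dynamics of heavy atoms and molecules: from Schr\"odinger to Vlasov-Poisson with point nuclei}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Schr\"odinger dynamics of an atom or a molecule with $N$ electrons and fixed point nuclei of charges proportional to $N$, driven by a time-dependent external potential. None of the Coulomb potentials is regularized. We prove that, as $N\to\infty$, the evolution of the ground state follows the Vlasov-Poisson equation, in trace norm and at every time on the Thomas-Fermi scale. This is a time-dependent counterpart of the theorem of Lieb and Simon. The main step is a global weak-strong uniqueness theorem for the Vlasov-Poisson equation with attractive point nuclei, for discontinuous data that fill the phase space at low energy.
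\end{abstract}

\maketitle

\renewcommand{\contentsname}{Table of Contents}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

An atom with many electrons is a semiclassical object. Lieb and Simon~\cite{LiebSimon} proved that, as the nuclear charge tends to infinity, its ground state is described by Thomas-Fermi theory: the electrons fill a region of the classical phase space at the largest density allowed by the Pauli principle. When an external field drives the atom out of equilibrium, this region is expected to move according to the Vlasov-Poisson equation.

This paper proves that it does, for atoms and molecules and for all times. The obstacle is the attraction of the nuclei, which makes the density, the velocities and the self-consistent force unbounded. We get past it by adapting an idea of Lafleche and Saffirio~\cite{LS}. In an $L^1$ comparison of two solutions, the Coulomb singularity can be made to act on the better one, so that little more than the mass of the other is needed.

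\subsection{Context and state of the art}

\subsubsection{Heavy atoms}
Fix distinct points $X_1,\dots,X_{k_0}\in\R^3$ and numbers $\zeta_1,\dots,\zeta_{k_0}>0$. Consider $N$ electrons and nuclei of charges $N\zeta_k$ located at $N^{-1/3}X_k$, in atomic units. Measure lengths in units of $N^{-1/3}$ and times in units of $N^{-1}$, which are the size and the period of a typical orbit. The Schr\"odinger equation then reads
\begin{equation}\label{eq:Schr}
\begin{gathered}
i\hbar\,\partial_t\Psi_N=H_N(t)\Psi_N,\qquad \hbar=N^{-1/3},\\
H_N(t)=\sum_{j=1}^N\Big(\frac{|\opp_j|^2}{2}+V(x_j)+U(t,x_j)\Big)+\frac1N\sum_{j<l}K(x_j-x_l),
\end{gathered}
\end{equation}
where $\Psi_N$ is a unit vector of $\bigwedge^NL^2(\R^3,\mathbb C^2)$, $\opp=-i\hbar\nabla$, and
\[
K(x)=\frac1{|x|},\qquad V(x)=-\sum_k\frac{\zeta_k}{|x-X_k|}.
\]
We have added an external potential $U$. It is assumed smooth on $\R_+\times\R^3$ and bounded with all its derivatives, but it need not be small.

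Let $E_N$ be the bottom of the spectrum of $H_N$ for $U=0$, and suppose that the system is neutral or positively charged, $\sum_k\zeta_k\geq1$. By~\cite{LiebSimon}, $E_N/N$ converges to the minimum of
\[
\cE_{\TF}(\rho)=\frac3{10}(3\pi^2)^{2/3}\int\rho^{5/3}+\int V\rho+\frac12\int\rho\,K*\rho
\]
over $\rho\geq0$ with $\int\rho\leq1$. The minimizer $\rho^{\TF}$ is unique and has mass one. For some $\mu\leq0$, it is the spatial density of
\begin{equation}\label{eq:TF}
f^{\TF}(x,\xi)=\fb\ \one\Big\{\frac{|\xi|^2}2+V(x)+K*\rho^{\TF}(x)\leq\mu\Big\},\qquad \fb:=\frac2{(2\pi)^3}.
\end{equation}
The convergence of ground states in phase space is studied in~\cite{FLS}. Time-dependent versions of the theory go back to Bloch~\cite{Bloch}. The kinetic one, used for instance for strongly excited clusters~\cite{CRSU}, is
\begin{equation}\label{eq:Vlasov}
\partial_tf+\xi\cdot\nabla_xf-\nabla(V+U+K*\rho_f)\cdot\nabla_\xi f=0,\qquad\rho_f=\int f\dd\xi.
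\end{equation}

\subsubsection{Mean-field and semiclassical limits}
For smooth potentials, the Vlasov equation was derived from fermionic dynamics by Narnhofer and Sewell~\cite{NS} and Spohn~\cite{Spohn}, and the Hartree-Fock equation by Benedikter, Porta and Schlein~\cite{BPS}. For the Coulomb repulsion, the result of~\cite{PRSS} is conditional on commutator bounds for the Hartree-Fock solution, and~\cite{CLL} uses a cut-off depending on $N$. Chong, Lafleche and Saffirio~\cite{CLS} treat regular mixed states with interactions $|x|^{-a}$, $a<1/2$, and stronger singularities with a cut-off or for times that vanish in the limit. Starting from the Hartree equation, the Coulomb case is covered along subsequences by Lions and Paul~\cite{LP}, and in strong norms for regular data by~\cite{LS}. Semiclassical propagation through an attractive Coulomb center is understood for one particle~\cite{GK,Keraani}. We know of no derivation of~\eqref{eq:Vlasov} from~\eqref{eq:Schr} in the presence of nuclei, even for short times.

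\subsubsection{Vlasov equation with point charges}
Repulsive point charges were treated by Marchioro, Miot and Pulvirenti~\cite{MMP}. For attractive ones, solutions were constructed without uniqueness in~\cite{CMMP} in dimension two and in~\cite{CZW} in dimension three. Small spherically symmetric solutions are studied in~\cite{CL,KW}. The papers~\cite{KW,Wu} record the general three-dimensional problem as open. The datum~\eqref{eq:TF} is particularly singular, since it contains collision orbits and bound orbits of arbitrarily short period. Its density behaves like $|x-X_k|^{-3/2}$, far outside the uniqueness class of Loeper~\cite{Loeper}.

\subsubsection{Key novelties}
We show that the Pauli principle neutralizes the worst part of the singularity. A completely filled region of phase space does not change when it is stirred, so the fast inner orbits only contribute a static potential. The first task is to prove that the deep levels stay filled, for \emph{every} weak solution. This is where the $L^1$ argument of~\cite{LS} enters.

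The remaining electrons have bounded energy but still come arbitrarily close to the nuclei. We prove that their motion is unique and that their energies stay bounded on bounded time intervals. The resulting uniqueness class is large enough to contain all the limit points of~\eqref{eq:Schr}. As a consequence, no semiclassical regularity has to be assumed or propagated for the quantum state.

\subsubsection{Open problems}
Our argument uses compactness and gives no rate. We do not treat moving nuclei. The results concern fractions of order one of the electrons, so they do not describe the individual innermost or valence electrons.

\subsubsection{Structure of the paper}
Section~\ref{sec:strategy} presents the method and the $L^1$ weak-strong estimate. Section~\ref{sec:char} describes the characteristics near the nuclei. Section~\ref{sec:Vlasov} proves the well-posedness of~\eqref{eq:Vlasov}, and Section~\ref{sec:quantum} passes to the limit in~\eqref{eq:Schr}. The appendices contain a lemma on the Kepler problem and the construction of weak solutions.

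\subsection{Main results}

\subsubsection{Weak and saturated solutions}
We write $z=(x,\xi)$ and
\[
e(x,\xi):=\frac{|\xi|^2}2+V(x),\qquad M_2(g):=\int|\xi|^2g\dd z.
\]
Let $\cM_{\fb}$ be the set of functions on $\R^6$ with $0\leq g\leq\fb$ and $\int g\leq1$. A \emph{weak solution} on $[0,T]$ is a map $g:[0,T]\to\cM_{\fb}$, continuous for the weak-$*$ topology of $L^\infty$, which satisfies $\int_0^TM_2(g)\dd t<\infty$ and solves~\eqref{eq:Vlasov} in the sense of distributions. This makes sense because the force is locally integrable.

For $\Lambda\geq2$, we call $g\in\cM_{\fb}$ \emph{$\Lambda$-saturated} if
\[
g=\fb\ \text{ a.e. on }\{e<-\Lambda\},\qquad g=0\ \text{ a.e. on }\{e>\Lambda\},
\]
and \emph{saturated} if this holds for some $\Lambda$. No regularity is required in between. Since $K*\rho^{\TF}$ is bounded, $f^{\TF}$ is saturated.

\subsubsection{Toeplitz operators and Husimi functions}
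Define
\[
\varphi_z(y)=(\pi\hbar)^{-3/4}e^{-|y-x|^2/(2\hbar)}e^{i\xi\cdot y/\hbar},\qquad
\Op(a)=\int a(z)\,|\varphi_z\rangle\langle\varphi_z|\,\frac{\mathrm dz}{(2\pi\hbar)^3},
\]
where $\Op(a)$ acts trivially on the spin. The Husimi function $f_N^{(k)}$ of $\Psi_N$ is the probability density on $\R^{6k}$ such that
\[
\int a_1(z_1)\cdots a_k(z_k)\,f_N^{(k)}=\big\langle\Psi_N,\Op(a_1)\otimes\dots\otimes\Op(a_k)\otimes1\ \Psi_N\big\rangle.
\]
The one-particle density matrix $\gamma_N$ is normalized by $\Tr\gamma_N=N$, so that $0\leq\gamma_N\leq1$. The spatial density $\rho_N$ is normalized to have mass one.

\subsubsection{Theorems}
We begin with the evolution of the ground state.

\begin{thm}\label{thm:atom}
Assume $\sum_k\zeta_k\geq1$ and $U(0,\cdot)=0$. Let $\Psi_N$ solve~\eqref{eq:Schr} with
\begin{equation}\label{eq:ground}
\langle\Psi_N(0),H_N(0)\Psi_N(0)\rangle\leq E_N+o(N).
\end{equation}
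Equation~\eqref{eq:Vlasov} has a unique global weak solution with initial datum $f^{\TF}$. It has the form $f(t)=\fb\,\one_{\Omega_t}$, and for every $t\geq0$
\[
\lim_{N\to\infty}\frac1N\Tr\big|\gamma_N(t)-\Op(\one_{\Omega_t})\big|=0.
\]
In particular $\rho_N(t)\to\rho_f(t)$ in $L^1(\R^3)$.
\end{thm}

This is deduced from a statement about general initial states.

\begin{thm}\label{thm:general}
Let $f^\init$ be a saturated probability density. Let $\Psi_N$ solve~\eqref{eq:Schr} with $\langle\Psi_N(0),H_N(0)\Psi_N(0)\rangle\leq CN$, and assume that $f_N^{(k)}(0)\to(f^\init)^{\otimes k}$ narrowly for $k=1,2$. Then for all $k\geq1$ and $t\geq0$,
\[
f_N^{(k)}(t)\to f(t)^{\otimes k}\quad\text{narrowly},
\]
where $f$ is the weak solution of~\eqref{eq:Vlasov} with initial datum $f^\init$.
\end{thm}

Both results rest on the following theorem about the limit equation.

\begin{thm}\label{thm:Vlasov}
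Let $f^\init$ be saturated and $T>0$. Equation~\eqref{eq:Vlasov} has exactly one weak solution $f$ on $[0,T]$ with $f(0)=f^\init$. There is $\Lambda_T$ such that $f(t)$ is $\Lambda_T$-saturated for all $t\leq T$. Moreover, $f$ is transported by a volume-preserving flow, and almost every trajectory of this flow avoids the nuclei.
\end{thm}

\subsection{Discussion}

\subsubsection{The role of saturation}
Some condition on the datum is to be expected. Even without nuclei, bounded finite-energy solutions need not be unique, as shown by Huang, Wu and Xiong~\cite{HWX}, who also prove uniqueness under a growth condition on the moments. Our condition near the nuclei resembles the assumption of constant vorticity near a point vortex in the vortex-wave system~\cite{LM}. The difference is that here the nonconstant part of $f$ reaches the singularity.

\subsubsection{The Hartree-Fock approximation}
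Let $\gamma^{\HF}_N(t)$ be orthogonal projections of rank $N$, with normalized density $\rho_N^{\HF}$, which solve
\[
i\hbar\,\partial_t\gamma_N^{\HF}=\Big[\frac{|\opp|^2}2+V+U+K*\rho^{\HF}_N-\mathsf X,\gamma_N^{\HF}\Big],\qquad\mathsf X(x,y)=\frac{\gamma_N^{\HF}(x,y)}{N|x-y|}.
\]
Assume that $\Tr(|\opp|^2\gamma_N^{\HF}(t))\leq C(1+t)N$, which is the bound given by the energy identity.

\begin{cor}\label{cor:HF}
In the setting of Theorem~\ref{thm:atom}, suppose that the Slater determinant associated with $\gamma_N^{\HF}(0)$ also satisfies~\eqref{eq:ground}. Then $\Tr|\gamma_N(t)-\gamma_N^{\HF}(t)|=o(N)$ for every $t\geq0$.
\end{cor}

\section{Strategy}\label{sec:strategy}

A commutator inequality will show that every limit point of the quantum dynamics is a mixture of weak solutions of~\eqref{eq:Vlasov}. About these we know only the Pauli bound and a bound on the kinetic energy. We must therefore prove uniqueness in a large class.

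The stability estimate of~\cite[Proposition~2.1]{LS} does this when one solution satisfies $\int|\nabla_\xi f|\dd\xi\in L^{3,1}$. For a nonconstant saturated function of $e$, this integral is at least of order $|x-X_k|^{-1}$, so the criterion fails by a logarithm even in the best case. We also have no control of derivatives at positive times. We therefore apply the argument of~\cite{LS} to explicit barriers, which depend mostly on the energy, in place of a regular solution. It shows that weak solutions stay saturated. Saturated solutions are then compared along their characteristics.

\subsection{Notation and the filled core}
Constants $C,c>0$ may always depend on the nuclei and on $U$. We set
\[
r(x):=\min\{1,|x-X_1|,\dots,|x-X_{k_0}|\},
\]
so that $|\nabla^jV|\leq Cr^{-1-j}$ for $j\leq2$. For $\Lambda\geq1$,
\begin{equation}\label{eq:window}
|\xi|\leq C\Big(\Lambda+\frac1r\Big)^{1/2}\ \text{ if }e\leq\Lambda,\qquad
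\big|\{\xi:|e|\leq\Lambda\}\big|\leq C\Lambda\Big(\Lambda+\frac1r\Big)^{1/2}.
\end{equation}
Thus a bounded range of energies carries a density of order $r^{-1/2}$ only. If $0\leq n\leq r^{-1/2}$ and $\int n\leq1$, then scaling near each nucleus gives
\begin{equation}\label{eq:conv}
\int\frac{r(x')^{-\beta}\,n(x')}{|x-x'|^2}\dd x'\leq C_\beta
\begin{cases}
1&\text{if }\beta=0,\\
\log(2/r(x))&\text{if }\beta=\frac12,\\
r(x)^{1/2-\beta}&\text{if }\frac12<\beta<\frac52.
\end{cases}
\end{equation}
We also use the classical bound $\int\rho_g^{5/3}\leq CM_2(g)$ for $g\in\cM_{\fb}$.

Fix a smooth function $\theta:\R\to[0,1]$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. The density and the potential of the core are
\[
\rho^c_\Lambda:=\fb\int\theta(e/\Lambda)\dd\xi,\qquad W_\Lambda:=K*\rho^c_\Lambda.
\]
We have $\rho^c_\Lambda=F(-V)$, where $F$ is smooth, vanishes on $[0,1]$, and satisfies $0\leq F'(s)\leq C\sqrt s$. Hence $\rho_\Lambda^c$ has compact support, $\rho_\Lambda^c\leq Cr^{-3/2}$ and $|\nabla\rho_\Lambda^c|\leq Cr^{-5/2}$. It follows that $W_\Lambda$ is smooth away from the nuclei and that
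\begin{equation}\label{eq:W}
|W_\Lambda|\leq C,\qquad|\nabla W_\Lambda|\leq Cr^{-1/2},\qquad|\nabla^2W_\Lambda|\leq Cr^{-3/2}.
\end{equation}
We write $\rho^c=\rho^c_1$, $W=W_1$ and $h:=e+W$.

As in~\cite{LS}, we decompose $K$ into Gaussians. For $\tau\geq1$, let
\[
\Kr(x):=\int_0^\tau e^{-\pi u|x|^2}\frac{\mathrm du}{\sqrt u},\qquad
\Ks(x):=\int_\tau^\infty e^{-\pi u|x|^2}\frac{\mathrm du}{\sqrt u}=K(x)-\Kr(x).
\]
The weak form of~\eqref{eq:Vlasov} is $\frac{\mathrm d}{\mathrm dt}\int ag=\cB_t(a,g)$ for $a\in C_c^\infty(\R^6)$, where
\[
\cB_t(a,g):=\int\big(\xi\cdot\nabla_xa-\nabla(V+U+K*\rho_g)\cdot\nabla_\xi a\big)\,g.
\]
Define $\cB^\tau_t$ by replacing $K$ with $\Kr$, both in the interaction and in $V$. Since $\|\nabla\Ks\|_{L^1}\leq C\tau^{-1/2}$,
\begin{equation}\label{eq:Btau}
|\cB_t(a,g)-\cB_t^\tau(a,g)|\leq C_a\,\tau^{-1/2}\qquad\text{for }g\in\cM_{\fb}.
\end{equation}

\begin{remark}\label{rem:cont}
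The functional $\cB_t^\tau(a,\cdot)$ is defined and bounded on all positive measures of mass at most one. If $\rho_g$ is computed with a smooth cut-off at $|\xi|\sim n$, the functional becomes continuous for the vague topology, and it changes by at most $C_{a,\tau}M_2(g)/n^2$.
\end{remark}

\subsection{The \texorpdfstring{$L^1$}{L1} weak-strong estimate}

\begin{prop}\label{prop:weak_strong}
For every $\Lambda\geq2$ there are $\Lambda'$ and $T'>0$ with the following property. If $g$ is a weak solution on $[0,T]$ and $g(t_0)$ is $\Lambda$-saturated, then $g(t)$ is $\Lambda'$-saturated for $t_0\leq t\leq\min\{T,t_0+T'\}$.
\end{prop}

\begin{proof}
We take $t_0=0$ and allow constants to depend on $\Lambda$.

\step{1. Barriers}
Let $Y\in C_c^\infty(\R^3,\R^3)$ be equal to $x-X_k$ near each $X_k$, and set $\eta_\pm:=\pm h-Y\cdot\xi$. Since $|Y|\leq Cr$, we have $|\eta_\pm\mp e|\leq C(1+|e|)^{1/2}$. We can thus choose $\Lambda_0$, and then $\Lambda'\geq\Lambda$, such that
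\[
\eta_\pm\geq\Lambda_0\ \Longrightarrow\ \pm e>\Lambda,\qquad\quad
\pm e>\Lambda'\ \Longrightarrow\ \eta_\pm>\Lambda_0+2.
\]
Let $g_+:=g$ and $g_-:=\fb-g$ be the densities of particles and of holes. Both solve $(\partial_t+\sfT)g_\pm=0$, where $\sfT$ is the transport operator of~\eqref{eq:Vlasov} with the force of $g$. Decompose
\[
g=\fb\,\theta(e)+\big(g-\fb\,\theta(e)\big)\one_{|e|\leq\Lambda'}+b,\qquad b:=g_+\one_{e>\Lambda'}-g_-\one_{e<-\Lambda'}.
\]
We want to prove that $b=0$. The force is $-\nabla(V+W)+G+E$, where $E=-\nabla K*\rho_b$. The field $G$ comes from $U$ and from the middle term, and is bounded by~\eqref{eq:window} and~\eqref{eq:conv}.

We have $\sfT h=\xi\cdot(G+E)$. Near $X_k$, $|\xi|^2-Y\cdot\nabla V=2e+\zeta_k/r+O(1)$. Hence $\sfT(Y\cdot\xi)\geq c/r-C-C|E|$ on $\{|e|\leq\Lambda'\}$, and on this set
\[
\sfT\eta_\pm\leq Cr^{-1/2}-\frac cr+Cr^{-1/2}|E|\leq B+Cr^{-1/2}|E|
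\]
for a constant $B>0$. Let $\psi$ be smooth and nondecreasing, with $\psi=0$ on $(-\infty,0]$ and $\psi=1$ on $[1,\infty)$. For $t\leq1/B$, define
\[
a_\pm:=\psi(\eta_\pm-\Lambda_0-Bt),\qquad\Phi(t):=\int a_+g_++a_-g_-.
\]
This is finite, because $\{e\leq-1\}$ has finite volume. Moreover $\Phi(0)=0$, $\|b\|_{L^1}\leq\Phi$, and
\[
(\partial_t+\sfT)a_\pm\leq Cr^{-1/2}|E|\,\one_{\Lambda\leq\pm e\leq\Lambda'}.
\]
Using $a_\pm$ as test functions, we obtain
\begin{equation}\label{eq:Phi}
\Phi(t)\leq C\int_0^t\!\!\int|E|\,r^{-1/2}\,n\dd x\dd t',\qquad n:=\sum_\pm\int g_\pm\one_{\Lambda\leq\pm e\leq\Lambda'}\dd\xi.
\end{equation}

\step{2. Justification of~\eqref{eq:Phi}}
Let $\chi\in C_c^\infty((-2,2),[0,1])$ be equal to $1$ on $[-1,1]$. Multiply $a_\pm$ by $\chi(h/p)\,\chi(|x|/p')\,(1-\chi(r/s))$, which gives admissible test functions. At fixed $p$, the error due to the last factor is at most $C_p\,s^{-1}\int_{r\leq2s}r^{-1}\dd x=O(s)$, and the error due to the second one is $O(1/p')$. We let $s\to0$ and $p'\to\infty$.

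Set $\rho_\pm=\int a_\pm g_\pm\dd\xi$. By~\eqref{eq:window}, the error due to the first factor is bounded by the time integral of
\[
\frac C{\sqrt p}\int_{r\geq1/p}(1+|E|)\,\rho_\pm\dd x+C\int_{r\leq1/p}\frac{1+|E|}r\dd x.
\]
Each of $\rho=\rho_b,\rho_\pm$ satisfies $\|\rho\|_{L^{3/2}}^2\leq\|\rho\|_{L^1}^{1/3}\|\rho\|_{L^{5/3}}^{5/3}\leq C(1+M_2(g))$. The Hardy-Littlewood-Sobolev inequality gives $\|E\|_{L^3}\leq C\|\rho_b\|_{L^{3/2}}$. As $M_2(g)$ is integrable in time, the error vanishes when $p\to\infty$.

\step{3. Moving the kernel}
We have $n\leq Cr^{-1/2}$ and $\int n\leq C$. Following~\cite{LS}, we let $\nabla K$ act on this controlled density instead of on $\rho_b$. By~\eqref{eq:conv} and H\"older's inequality on $\{r\leq s\}$, for every $s\in(0,1)$,
\[
\int|E|\,r^{-1/2}n\leq C\int|\rho_b|\log\frac2r\leq C\,\Phi\log\frac2s+Cs\,\|\rho_b\|_{L^{5/3}}.
\]
Gr\"onwall's lemma yields $\Phi(t)\leq C_g\,s\,(2/s)^{Ct}$, where only $C_g$ depends on $g$. Letting $s\to0$, we find $\Phi=0$, hence $b=0$, for $t<\min\{1/B,1/C\}$.
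\end{proof}

\section{Characteristics of saturated solutions}\label{sec:char}

Let $f$ be a weak solution which is $Q^2$-saturated at all times in a compact interval $I$. By~\eqref{eq:window}, $|\rho_f-\rho^c|\leq CQ^3+CQ^2r^{-1/2}\one_{r\leq Q^{-2}}$. This difference is also bounded in $L^1$, so the force is
\begin{equation}\label{eq:G}
-\nabla(V+W)+G,\qquad G:=-\nabla U-\nabla K*(\rho_f-\rho^c),\qquad|G|\leq CQ^2.
\end{equation}
Away from the nuclei $\rho_f$ is locally bounded, so the force is locally log-Lipschitz and in $W^{1,1}_{\mathrm{loc}}$ there. Each characteristic is therefore uniquely defined as long as it avoids the nuclei, and the local flow preserves volume. Along a characteristic, $\dot h=\xi\cdot G$. Near $X_k$ we also have the virial identity
\begin{equation}\label{eq:virial}
\frac12\frac{\mathrm d^2}{\mathrm dt^2}r^2=2e+\frac{\zeta_k}r+O(1+Q^2r).
\end{equation}

\begin{lem}\label{lem:passage}
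There is $c_0>0$ such that the following holds for every characteristic defined on $I$ with $|e|\leq Q^2$. The function $r^2$ is strictly convex on each component of $\{t:r<c_0Q^{-2}\}$, and for all $s>0$,
\begin{equation}\label{eq:passage}
|\{t\in I:r\leq s\}|\leq Cs^{3/2}(1+Q^3|I|),\qquad\int_I|\xi|\dd t\leq C\big(Q|I|+|I|^{2/3}\big).
\end{equation}
\end{lem}

\begin{proof}
For $c_0$ small, \eqref{eq:virial} gives $(r^2)''\geq c/r$ on each component. Inside a component, $\{r\leq s\}$ is thus an interval of length at most $Cs^{3/2}$. Crossing the shell $c_0/2\leq Q^2r\leq c_0$ takes a time at least $cQ^{-3}$, so at most $C(1+Q^3|I|)$ components meet $\{Q^2r\leq c_0/2\}$. This proves the first bound for $Q^2s\leq c_0/2$, and it is trivial for larger $s$.

If $|I|\leq Q^{-3}$, the first bound implies $\int_Ir^{-1/2}\leq C|I|^{2/3}$. Since $|\xi|\leq C(Q+r^{-1/2})$, the second bound follows by subdividing $I$.
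\end{proof}

\begin{prop}\label{prop:flow}
Let $f$ be a weak solution which is $\Lambda$-saturated on $[0,T]$. Along every characteristic,
\begin{equation}\label{eq:energy_char}
\sup|e|\leq2\inf|e|+C_{\Lambda,T}.
\end{equation}
Almost every characteristic exists on $[0,T]$. The flow $Z_t$ is a volume-preserving bijection up to null sets, and $f(t)\circ Z_t=f(0)$ almost everywhere.
\end{prop}

\begin{proof}
On a compact piece of a characteristic, apply Lemma~\ref{lem:passage} with $Q^2=\Lambda+\sup|e|$. Since $|\dot h|\leq C\Lambda|\xi|$, the oscillation of $e$ is at most $C_{\Lambda,T}\,Q$. This gives~\eqref{eq:energy_char}. A characteristic therefore has finite spatial length, and it can only stop by converging to a nucleus.

In that case it spends a time at least $cs^{3/2}$ in $\{r\leq s\}$ for all small $s$. On the other hand, for fixed $Q$, the set $\{r\leq s,\ |e|\leq Q^2\}$ has volume $O(s^{5/2})$. Volume preservation and Fatou's lemma show that the initial points of such characteristics form a null set. The same holds backward from any time.

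Near a compact piece of a characteristic, the mollifications of $f$ in $z$ solve the transport equation up to an error that vanishes in $L^1_{\mathrm{loc}}$, by the DiPerna-Lions commutator lemma~\cite[Lemma~II.1]{DL}. Integrating along the local volume-preserving flow gives $f(t)\circ Z_t=f(0)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Vlasov}}\label{sec:Vlasov}

\subsection{Uniqueness of saturated solutions}

\begin{prop}\label{prop:unique}
Let $f_1,f_2$ be weak solutions which are $\Lambda$-saturated on $[0,T]$, with $f_1(0)=f_2(0)$. Then $f_1=f_2$ on $[0,T']$ for some $T'>0$.
\end{prop}

The usual log-Lipschitz argument can absorb one factor $\ell=\log(1/\eps)$ acting on an error of size $\eps$. Our estimate for a passage near a nucleus loses $\ell^2$. However, this loss affects the energy, and an error in the energy displaces a particle only after it has left the nucleus. We exploit this by allowing a smaller error close to the nuclei than far from them.

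\begin{proof}
Constants may depend on $\Lambda$, and we may take $T\leq1$ small.

\step{1. Removing the core}
Let $m:=1-\theta(e/\Lambda)$. Saturation gives $f_i=\fb\,\theta(e/\Lambda)+mf_i$, and $mf_i$ is supported in $\{|e|\leq2\Lambda\}$. Define
\[
n_i:=\int mf_i\dd\xi,\qquad j_i:=\int\xi\,mf_i\dd\xi,\qquad\phi_i:=K*n_i.
\]
The core is static and carries no current, so $\partial_tn_i+\operatorname{div}j_i=0$ away from the nuclei. This extends to $\R^3$ because $|j_i|\leq C/r$. Hence $\phi_i$ is $C^1$ away from the nuclei, $\partial_t\phi_i=-\int\nabla K(\cdot-x')\cdot j_i(x')\dd x'$, and by~\eqref{eq:conv},
\begin{equation}\label{eq:phi}
|\phi_i|+|\nabla\phi_i|\leq C,\qquad|\partial_t\phi_i|\leq C\log(2/r).
\end{equation}
Along a characteristic of $f_i$, the energy $\sfH_i:=e+W_\Lambda+U+\phi_i$ satisfies $\dot\sfH_i=\partial_tU+\partial_t\phi_i$.

By~\eqref{eq:energy_char}, all characteristics that meet $\{|e|\leq2\Lambda\}$ start in a set $\{|e|\leq\Lambda_1\}$. We call its points \emph{labels}, discarding the null set where one of the flows is not defined. Let $\nu$ be the restriction of $f_1(0)\dd z$ to the labels. Each label gives two characteristics $(x_i,\xi_i)$, on which $|e|\leq C$. The image of $\nu$ under $x_i(t)$ has mass at most one and density at most $Cr^{-1/2}$.

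We write $\delta$ for the difference between the values of a quantity along the two characteristics, and we set
\[
r_i:=r(x_i),\qquad r:=\max\{r_1,r_2\},\qquad d:=\min\Big\{\frac14,\ \frac{|\delta x|}r+r^{1/2}|\delta\xi|\Big\}.
\]
Primes refer to a second label, which is integrated against $\nu$. For example, $\phi_i(x)=\int K(x-x_i')\,m_i'\dd\nu$.

\step{2. The bootstrap assumption}
Let $\Gamma\geq1$ be large, and let $\eps>0$ be small depending on $\Gamma$. The constants below depend on neither. Define
\begin{gather*}
\ell:=\log\frac1\eps,\qquad\lambda:=\Gamma\ell,\qquad D(t):=\eps\, e^{\lambda t},\qquad R:=\Big(\frac{2C_1}\lambda\Big)^{2/3},\\
\omega(r):=R^{5/6}+r^{1/6},\qquad\kappa(r):=D\,\omega(r)\,r^{-3/2},\qquad\kb:=\min\{1,\kappa\},
\end{gather*}
where $C_1$ is the constant in~\eqref{eq:outer_ode}, which depends only on $\Lambda$. We take $T\leq1/(2\Gamma)$. Then
\[
\eps\leq D\leq\sqrt\eps,\qquad R^{-1}\leq\ell\leq CR^{-3/2}.
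\]
Assume that, for all labels and up to some time,
\begin{equation}\label{eq:boot}
d\leq\kappa(r),\qquad|\delta\sfH|\leq R^{-7/3}D.
\end{equation}
We will improve both bounds by a factor $2$.

The function $\kappa$ is decreasing. Define $r_*$ by $\kappa(r_*)=1/8$, so that $\eps\leq r_*\leq C\eps^{1/3}<R$. We call a label \emph{resolved} when $r\geq r_*$. In that case $r_1$ and $r_2$ are comparable, $|\delta x|\leq r\kappa(r)$ and $|\delta\xi|\leq r^{-1/2}\kappa(r)$. For an unresolved label, $x_1$ and $x_2$ are close to the same nucleus, because they have moved by at most $CT^{2/3}$. In all cases,
\begin{equation}\label{eq:dx}
\kb(r)\leq CD(r+\eps)^{-3/2},\qquad|\delta x|\leq Cr\kb(r)\leq CD(r+\eps)^{-1/2}.
\end{equation}

\step{3. Potentials and fields}
Let $\Delta:=\|\phi_1-\phi_2\|_{L^\infty}$. By~\eqref{eq:W} and~\eqref{eq:phi},
\begin{equation}\label{eq:de}
|\delta e|\leq|\delta\sfH|+\Delta+C\kb(r).
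\end{equation}
For $r\geq R$ we also have the direct bound $|\delta e|\leq C\kappa(r)/r\leq CDr^{-7/3}$. Therefore
\[
|\delta m|\leq CD(r+R)^{-7/3}+C\kb(r)+C\Delta\,\one_{r\leq R}.
\]
Insert this and~\eqref{eq:dx} into
\[
|\phi_1(x)-\phi_2(x)|\leq\int\frac{|\delta m'|}{|x-x_1'|}\dd\nu+\sum_i\int\frac{|\delta x'|}{|x-x_i'|^2}\dd\nu.
\]
The bounds decrease with $r'$, so $r'$ can be replaced by $r_i'$. The density bound then gives $\Delta\leq CR^{-5/6}D+C\ell D+CR^{3/2}\Delta$. Absorbing the last term, we find
\begin{equation}\label{eq:dm}
\Delta\leq C\ell D,\qquad|\delta m|\leq C\ell\,\kappa(r).
\end{equation}

We claim that for a resolved label,
\begin{equation}\label{eq:fields}
|\delta(\nabla\phi)|\leq C\ell\,r^{1/2}\kappa(r),\qquad|\delta(\partial_t\phi)|\leq C\ell\,\kappa(r).
\end{equation}
Up to sign, both quantities have the form $\int\delta\big(\nabla K(x-x')\,b'\big)\dd\nu$, with $b=m$ or $b=m\xi$. Set $\alpha=0$ in the first case and $\alpha=1/2$ in the second, and let $w_i:=x_i-x_i'$. Then $|b_i'|\leq C(r_i')^{-\alpha}$. If the primed label is resolved, $|\delta b'|\leq C\ell\,(r')^{-\alpha}\kappa(r')$. If it is not, $\kappa(r_i')\geq1/8$ and we estimate the two terms of the difference separately. The unresolved labels and the terms containing $\delta b'$ thus contribute at most
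\begin{equation}\label{eq:source}
C\ell\sum_i\int\frac{(r_i')^{-\alpha}\,\kappa(r_i')}{|w_i|^2}\dd\nu\leq C\ell\,r^{1/2-\alpha}\kappa(r),
\end{equation}
by~\eqref{eq:conv} with $\beta=\alpha+\frac32$ and $\beta=\alpha+\frac43$. It remains to integrate, over resolved primed labels, the product of $(r')^{-\alpha}$ with
\[
|\nabla K(w_1)-\nabla K(w_2)|\leq C\sum_i\min\Big\{\frac1{|w_i|^2},\ \frac{r\kappa(r)+r'\kappa(r')}{|w_i|^3}\Big\}.
\]
Where $|w_i|\leq r_i/2$, $r'$ is comparable to $r$, and the integral is at most $Cr^{1/2-\alpha}\kappa(r)\log(1/\kappa(r))$. Where $|w_i|\geq r_i/2$, we have $r_i'\leq3|w_i|$, so the term with $r'\kappa(r')$ is covered by~\eqref{eq:source}. The term with $r\kappa(r)$ is at most $Cr^{1/2-\alpha}\kappa(r)\log(2/r)$, as one sees by separating $r_i'\leq r$ from $r_i'>r$. Since $\kappa(r)\geq\eps$ and $r\geq\eps$, this proves~\eqref{eq:fields}.

\step{4. The energy}
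Step~3 uses only~\eqref{eq:boot} and $\eps\leq D\leq\sqrt\eps$. To estimate a quantity at time $t$, we may therefore use the constant value $D=D(t)$ at all earlier times. We do so here and in Step~6.

For $s\leq t$, let $\underline r(s):=\min_{[0,s]}r_1$. By~\eqref{eq:passage}, the times at which $r_1\sim2^{-p}$ contribute at most $C\min\{2^{-3p/2},D\,\omega(2^{-p})\}$ to the integral of $\kb(r)\leq\kb(r_1)$. Summing over $p$,
\begin{equation}\label{eq:int_kappa}
\int_0^s\kb(r)\leq CD\Big(1+R^{5/6}\min\Big\{\ell,\log\frac2{\underline r(s)}\Big\}\Big)\leq CR^{-2/3}D.
\end{equation}
When the label is resolved, $|\delta\dot\sfH|\leq C\ell\,\kb(r)$ by~\eqref{eq:fields}. By~\eqref{eq:phi} and~\eqref{eq:passage}, the other times contribute at most $Cr_*^{3/2}\log(2/r_*)\leq C\ell D$. Hence
\begin{equation}\label{eq:dH}
|\delta\sfH(s)|\leq C\ell D\Big(1+R^{5/6}\min\Big\{\ell,\log\frac2{\underline r(s)}\Big\}\Big)\leq CR^{-13/6}D.
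\end{equation}
This improves the second bound in~\eqref{eq:boot} by a factor $CR^{1/6}$.

\step{5. Away from the nuclei}
For $T$ small, Lemma~\ref{lem:passage} shows that $\{t\leq T:r_1<R\}$ is empty or an interval. Indeed, between two visits the particle would have to reach a fixed distance from the nucleus. Outside this interval the label is resolved. There, the quantity $\mathsf d:=r_1^{1/2}|\delta x|+r_1^2|\delta\xi|$ is comparable to $r^{3/2}d$. Using $|\dot r_1|\leq Cr_1^{-1/2}$, the bound $Cr^{-3}$ on the Hessian of $V+W_\Lambda+U$, and~\eqref{eq:fields}, we get
\begin{equation}\label{eq:outer_ode}
\dot{\mathsf d}\leq C_1r_1^{-3/2}\,\mathsf d+C\ell\,r_1\omega(r_1)D\leq\frac\lambda2\,\mathsf d+C\ell\,r_1\omega(r_1)D.
\end{equation}
If $r_1(t)\geq R$, then $r_1(t-s)\leq r_1(t)+Cs^{2/3}\leq Cr_1(t)(1+\lambda s)$. Let $t_1$ be the left end of the time interval under consideration, so that either $t_1=0$ or $r_1(t_1)=R$. Then
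\[
\mathsf d(t)\leq e^{\lambda(t-t_1)/2}\,\mathsf d(t_1)+C\ell\,\big(r_1\omega(r_1)D\big)(t)\int_0^\infty e^{-\lambda s/2}(1+\lambda s)^2\dd s.
\]
Since $d(0)=0$ and $\omega$ is increasing, this implies
\begin{equation}\label{eq:outer}
\frac d{\kappa(r)}(t)\leq C\,\frac d{\kappa(r)}(t_1)+\frac{C\,r(t)}\Gamma.
\end{equation}

\step{6. Near a nucleus}
Let $t_-$ be the left end of the interval $\{r_1<R\}$ and let $t$ belong to its closure. On $[t_-,t]$ we have $r\leq2R$ by~\eqref{eq:boot}, and $t-t_-\leq CR^{3/2}$. Let $X_k$ be the nucleus concerned. With $y=x-X_k$, $\zeta=\zeta_k$ and $\sigma=y\cdot\xi$, introduce
\begin{equation}\label{eq:Kepler}
e_0=\frac{|\xi|^2}2-\frac\zeta{|y|},\quad L=y\times\xi,\quad A=\xi\times L-\frac{\zeta y}{|y|},\quad\Theta=\zeta|y|\sigma-\frac{\sigma^3}3.
\end{equation}
These are the Kepler energy, the angular momentum, the Runge-Lenz vector, and a multiple of Barker's expression for the time since pericenter on a parabola. Writing $\dot\xi=-\zeta y/|y|^3+S$, we compute
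\begin{gather*}
\dot L=y\times S,\qquad\dot A=S\times L+\xi\times(y\times S),\\
\dot\Theta=\zeta^2+(\zeta|y|-\sigma^2)(2e_0+y\cdot S).
\end{gather*}
We have $|S_i|\leq Cr_i^{-1/2}$. For a resolved label, $|\delta S|\leq Cr^{-1/2}(1+\ell r)\kappa(r)$ by~\eqref{eq:W} and~\eqref{eq:fields}. Since $\ell\leq CR^{-3/2}$, it follows that
\begin{equation}\label{eq:inner_ode}
|\delta\dot L|+R^{1/2}|\delta\dot A|\leq C\kb(r),\qquad|\delta\dot\Theta|\leq Cr\kb(r)+Cr|\delta e_0|.
\end{equation}
These bounds also hold for an unresolved label, because $|\dot L_i|+|\dot A_i|\leq C$ and $|\dot\Theta_i-\zeta^2|\leq Cr$. Moreover, by~\eqref{eq:de} and~\eqref{eq:dm},
\begin{equation}\label{eq:de0}
|\delta e_0|\leq|\delta\sfH|+C\ell D+C\kb(r).
\end{equation}

At time $t_-$ we have $d\leq CR\,\kappa(R)$, either by~\eqref{eq:outer} with $t_1=0$ or because $t_-=0$. Thus $|\delta\Theta|\leq CRD$ and $|\delta L|+R^{1/2}|\delta A|\leq CD$ at that time. From~\eqref{eq:inner_ode} and~\eqref{eq:int_kappa}, at time $t$,
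\[
|\delta L|+R^{1/2}|\delta A|\leq CR^{-2/3}D.
\]

For $\Theta$, a dyadic sum gives $\int_{t_-}^tr\,(\kb(r)+\ell D)\leq CRD$. To integrate $r|\delta\sfH|$, recall that $r_1$ first decreases and then increases. While it decreases, $\underline r=r_1$, so the first bound in~\eqref{eq:dH} gives a contribution at most
\[
CR^{5/2}\ell D\,\big(1+R^{5/6}\log(2/R)\big)\leq CRD.
\]
The increasing part lasts at most $Cr(t)^{3/2}$, and there we use the second bound in~\eqref{eq:dH}. Hence
\[
|\delta\Theta(t)|\leq CRD+Cr(t)^{3/2}R^{-7/6}D.
\]

Lemma~\ref{lem:Kepler} recovers $d$ from the quantities~\eqref{eq:Kepler}. With~\eqref{eq:de0} and $r\leq2R$, it gives at time $t$
\begin{align*}
r^{3/2}d&\leq C\big(|\delta\Theta|+r|\delta L|+r^{3/2}|\delta A|+r^{5/2}|\delta e_0|\big)\\
&\leq CD\big(R+rR^{-2/3}+r^{3/2}R^{-7/6}+r^{5/2}R^{-13/6}\big)\leq CR^{1/6}\,\omega(r)\,D.
\end{align*}
In other words, $d\leq CR^{1/6}\kappa(r)$.

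\step{7. Conclusion}
By Step~6 and~\eqref{eq:outer}, $d\leq C(R^{1/6}+\Gamma^{-1})\kappa(r)$ at all the times considered. Choose $\Gamma$ large and then $\eps$ small. Together with~\eqref{eq:dH}, this improves~\eqref{eq:boot} by a factor~$2$.

The functions $\delta\sfH$ and $r^{3/2}d/\omega(r)$ vanish at $t=0$. For fixed $\eps$, they are equicontinuous in time over the labels. For the first, this follows from~\eqref{eq:phi} and~\eqref{eq:passage}. For the second, the positions are equicontinuous, the function is small when $r$ is small, $d=1/4$ when $\min_ir_i\leq3r/4$, and in the remaining case both momenta are Lipschitz. Therefore~\eqref{eq:boot} holds on all of $[0,T]$, with $T$ independent of $\eps$. Letting $\eps\to0$ gives $d=0$ for every label, and so $f_1=f_2$.
\end{proof}

\subsection{Bound on the energies}

The next estimate adapts the method of Pfaffelmoser~\cite{Pfaffelmoser} and Schaeffer~\cite{Schaeffer}. As in~\cite{MMP}, the energy of a particle replaces its speed. Here the trajectories may in addition turn many times around a nucleus.

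\begin{prop}\label{prop:global}
Let $f$ be a weak solution which is $Q^2$-saturated on a compact interval $I$, with $|I|\leq Q^{-2}$ and $M_2(f)\leq M$ on $I$. Let $(x^*,\xi^*)$ be a characteristic with $|e|\leq Q^2$ on $I$. If $Q$ is large enough, then along it
\[
\int_I|\dot h|\dd t\leq C_M\log Q.
\]
\end{prop}

\begin{proof}
Constants may depend on $M$. If $|I|\leq Q^{-3}$, the result follows from~\eqref{eq:G} and~\eqref{eq:passage}, so we assume the opposite. The same bounds show that any characteristic with $|e|\leq Q^2$ has length at most $C/Q$ on $I$, and that $e$ varies by at most $CQ$ along it.

\step{1. Reduction}
Define
\[
\cE(t):=\int\frac{f(t,x,\xi)}{(|x-x^*(t)|+Q^{-2})^2}\dd z.
\]
Where $r\leq Q^{-2}$, we have $|\rho_f-\rho^c|\leq CQ^2r^{-1/2}$. Elsewhere $\rho_f\leq CQ^3$, and $\rho^c\leq Cr^{-3/2}$ has compact support. It follows that $|G(t,x^*(t))|\leq CQ+C\cE(t)$.

Every particle with $e\leq Q^2$ has speed at most $CQ$ outside $\{r\leq Q^{-2}\}$, so it moves by at most $CQ^{-2}$ in a time $2Q^{-3}$. On an interval of length between $Q^{-3}$ and $2Q^{-3}$, $\cE$ thus varies by a bounded factor, while $\int|\xi^*|\leq CQ^{-2}$. Hence $\int_I|\dot h|\leq C+CQ\int_I\cE$, and it suffices to prove
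\begin{equation}\label{eq:goal}
\int_I\cE\dd t\leq CQ^{-1}\log Q.
\end{equation}

\step{2. Splitting the phase space}
Let $u:=\min\{|\xi|,|\xi-\xi^*(t)|\}$. The region $r\leq Q^{-2}$ has mass at most $CQ^{-3}$ and contributes at most $CQ$ to $\cE$. Outside it, $u\leq CQ$ on the support of $f$. The spatial density $n$ of the region $u\leq Q^{3/4}$ is at most $CQ^{9/4}$, so this region contributes at most $C\|n\|_{L^\infty}^{4/9}\|n\|_{L^{5/3}}^{5/9}\leq CQ$.

There remain $O(\log Q)$ regions $P\leq u\leq2P$, with $Q^{3/4}\leq P\leq CQ$. Fix one, and set $s:=\Gamma Q/P^3$ for a large constant $\Gamma$. Then
\[
s^{-1/2}\leq C\Gamma^{-1/2}P,\qquad s\leq\Gamma Q^{-5/4}.
\]
We take $Q$ large depending on $\Gamma$. The spatial density of the region is at most $CP^3$, so its points with $r\leq s$ or $|x-x^*|\leq s$ contribute at most $CP^3s=C\Gamma Q$. Call the other points of the region \emph{distant}. Since $|I|\leq Q^{-2}$, \eqref{eq:goal} will follow if the distant points contribute at most $C/Q$ to $\int_I\cE$.

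A particle that is distant at some time has $e\geq P^2/4$ at that time, if $\Gamma$ is large. As $P^2\geq Q^{3/2}$, it has $|\xi|^2/2\geq e\geq P^2/8$ throughout $I$. The total mass of these particles is thus at most $CP^{-2}$. It suffices to show that each of them satisfies
\begin{equation}\label{eq:one_particle}
\int_I\frac{\one_{\text{distant}}}{|x-x^*|^2}\dd t\leq\frac C{sP}.
\end{equation}

\step{3. Straightening}
Consider any characteristic with $|e|\leq Q^2$ on $I$. We claim that $I$ splits into at most three intervals, on each of which there are a Lipschitz curve $\tilde x$ and a constant vector $v$ such that
\[
|\dot{\tilde x}-v|\leq Cs^{-1/2},\qquad\tilde x=x\ \text{ whenever }r>s/2,
\]
with $C$ independent of $\Gamma$. Recall that $|\dot\xi|\leq C(r^{-2}+Q^2)$. If $r\geq1/Q$ on $I$, then $\xi$ varies by at most $C$ and we take $\tilde x=x$. Otherwise the particle stays within $C/Q$ of one nucleus $X_k$. Let $\bar e$ be its initial energy, so that $e=\bar e+O(Q)$, and note that $Qs$ is small.

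If $\bar e\leq1/s$, take $v=0$ and $\tilde x=X_k+(x-X_k)\min\{1,2r/s\}$. The claim follows from $|\xi|\leq C(1/s+1/r)^{1/2}$.

If $\bar e>1/s$, then $(r^2)''\geq2/s$ by~\eqref{eq:virial}. The set $\{r\leq s/2\}$ is an interval, on which we take $\tilde x$ constant and $v=0$. On the other intervals, $r^2\geq\max\{s^2/4,(t-t_0)^2/s\}$, where $t_0$ minimizes $r$ on $I$. There $\int r^{-2}\dd t\leq Cs^{-1/2}$, and we take $\tilde x=x$.

\step{4. Proof of~\eqref{eq:one_particle}}
Apply Step~3 to $x$ and to $x^*$, and intersect the two partitions. Consider first the distant times at which $r(x^*)>s/2$. On an interval containing such a time, $|v-v^*|\geq P-Cs^{-1/2}$. For $\Gamma$ large, the component of $\tilde x-\tilde x^*$ along $v-v^*$ then increases at a rate at least $P/2$. These times contribute at most
\[
\int\max\{s,|\tilde x-\tilde x^*|\}^{-2}\dd t\leq\frac C{sP}.
\]
At the other distant times, $|x^*-X_k|\leq s/2$ for some $k$, so that $|x-x^*|\geq|x-X_k|/2$. We repeat the argument with the constant curve $X_k$ in place of $x^*$, using $|\xi|\geq P$.
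\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:Vlasov}]
Appendix~\ref{app:existence} provides a global weak solution $f$ with $M_2(f(t))\leq C(1+t)$. Let $\Lambda(t)\in[2,\infty]$ be the least $\Lambda$ such that $f$ is $\Lambda$-saturated on $[0,t]$, and let $T_*:=\sup\{t:\Lambda(t)<\infty\}$. By Proposition~\ref{prop:weak_strong}, $T_*>0$. Suppose that $T_*$ is finite. The same proposition then forces $\Lambda(t)\to\infty$ as $t\uparrow T_*$.

Take $t_0<t<T_*$ close to $T_*$ and $Q^2=2\Lambda(t)$. By Proposition~\ref{prop:global}, on any subinterval of $[t_0,t]$ where a characteristic satisfies $|e|\leq Q^2$, its energy changes by at most $C(1+Q^2(t-t_0))\log Q$. Particles start from $\{e\leq\Lambda(t_0)\}$, holes start from $\{e\geq-\Lambda(t_0)\}$, and both are transported by the flow. Therefore
\[
\Lambda(t)\leq\Lambda(t_0)+C\big(1+\Lambda(t)(t-t_0)\big)\log\Lambda(t).
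\]
In particular, the jumps of $\Lambda$ are $O(\log\Lambda)$. The times $t_n:=\inf\{t:\Lambda(t)\geq2^n\}$ thus satisfy $\Lambda(t_n)=2^n+O(n)$, and then $t_{n+1}-t_n\geq c/n$ for large $n$. This contradicts $T_*<\infty$.

The statements about the flow are those of Proposition~\ref{prop:flow}. Finally, let $g$ be another weak solution on $[0,T]$ with the same datum. By weak continuity, there is a largest $t_0\leq T$ such that $g=f$ on $[0,t_0]$. If $t_0<T$, Proposition~\ref{prop:weak_strong} shows that $g$ stays saturated beyond $t_0$, and Proposition~\ref{prop:unique}, applied from time $t_0$, contradicts the maximality of $t_0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:atom} and Theorem~\ref{thm:general}}\label{sec:quantum}

\subsection{The commutator inequality}

We need a version of~\cite[Theorem~4.1]{LS} for the short-range part of the potential. The proof is the Gaussian argument of that paper, which itself develops~\cite{PRSS}. It is applied here to a test observable and not to the state.

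\begin{lem}\label{lem:commutator}
For $a\in C_c^\infty(\R^6)$ and $\tau\geq1$,
\[
\sup_{y\in\R^3}\Tr\big|[\Ks(\cdot-y),\Op(a)]\big|\leq C_a\,\hbar^{-2}\,\tau^{-1/8}.
\]
\end{lem}

\begin{proof}
For $b\in C_c^\infty(\R^6)$, the function $|\varphi_0|^2*\int|b|\dd\xi$ is bounded in $L^2\cap L^\infty$ uniformly in $\hbar$. For multiplication operators $\psi_1,\psi_2$, the Cauchy-Schwarz inequality then gives
\[
\Tr|\psi_1\Op(b)\psi_2|\leq\frac{C}{\hbar^3}\int|b(z)|\,\|\psi_1\varphi_z\|\,\|\psi_2\varphi_z\|\dd z\leq\frac{C_b}{\hbar^3}\|\psi_1\|_{L^4}\|\psi_2\|_{L^2},
\]
and the two norms can be exchanged. This bound is invariant under translations, so we take $y=0$. Let $\mathsf g_u=e^{-\pi u|x|^2}$. Differentiating $\mathsf g_{su}\Op(a)\,\mathsf g_{(1-s)u}$ in $s$ and using $[x,\Op(a)]=i\hbar\Op(\nabla_\xi a)$, we find
\[
[\mathsf g_u,\Op(a)]=-i\pi\hbar u\int_0^1\mathsf g_{su}\big(x\cdot\Op(\nabla_\xi a)+\Op(\nabla_\xi a)\cdot x\big)\,\mathsf g_{(1-s)u}\dd s.
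\]
Since $\|x\,\mathsf g_u\|_{L^4}=Cu^{-7/8}$ and $\|\mathsf g_u\|_{L^2}=Cu^{-3/4}$, the trace norm of this operator is at most $C_a\hbar^{-2}u^{-5/8}$. We integrate against $u^{-1/2}\dd u$ over $[\tau,\infty)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

We describe the limit by a probability law on one-particle densities. This viewpoint is due to Spohn~\cite{Spohn}, and it is combined with a superposition principle for bosonic hierarchies in~\cite{ALR}. We use the following form of that principle~\cite[Theorem~7.1]{AT}.

\emph{Let $(\Pi_t)_{t\in[0,T]}$ be a narrowly continuous family of probability measures on $\R^{\mathbb N}$. Suppose that it solves the continuity equation, tested on smooth cylindrical functions, for a Borel vector field each of whose components is bounded. Then the $\Pi_t$ are the time marginals of a probability measure on continuous curves, which is concentrated on integral curves of the field.}

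\begin{proof}[Proof of Theorem~\ref{thm:general}]
We fix $T$ and allow constants to depend on it.

\step{1. A priori bounds}
The energy grows by at most $CNt$. The Lieb-Thirring inequality~\cite{LT} reads $\int\rho_N^{5/3}\leq C\|\opp_1\Psi_N\|^2$ in our scaling. Since $V\in L^{5/2}+L^\infty$ and $K\geq0$, we obtain
\begin{equation}\label{eq:kinetic}
\|\opp_1\Psi_N(t)\|^2+\int\rho_N(t)^{5/3}\leq C.
\end{equation}
Let $\cM$ be the set of positive measures on $\R^6$ of mass at most one. It is compact and metrizable for the vague topology, and $\cM_{\fb}$ is a closed subset. Let $\Pi_N(t)$ be the law on $\cM$ of $N^{-1}\sum_j\delta_{z_j}$ under $f_N^{(N)}(t)$. For bounded functions $a$ on $\R^{6k}$,
\begin{equation}\label{eq:moments}
\int\Big(\int a\dd g^{\otimes k}\Big)\,\Pi_N(\mathrm dg)=\int a\,f_N^{(k)}+O(1/N).
\end{equation}
Moreover $\int M_2\dd\Pi_N=\|\opp_1\Psi_N\|^2+3\hbar/2\leq C$.

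Annihilation operators of unit vectors have norm one, so $f_N^{(k)}\leq\fb^{\,k}N^k(N-k)!/N!$. Any limit point $\Pi$ of $\Pi_N(t)$ therefore satisfies $\int(\int a\dd g)^k\dd\Pi\leq(\fb\int a)^k$ for $0\leq a\in C_c(\R^6)$. Letting $k\to\infty$, as in~\cite{FLS}, we get
\begin{equation}\label{eq:Pauli}
\Pi(\cM_{\fb})=1,\qquad\int M_2\dd\Pi\leq C.
\end{equation}

\step{2. The hierarchy}
Take real functions $a_1,\dots,a_k\in C_c^\infty(\R^6)$. Let $\mathsf A_j$ be $\Op(a_j)$ acting on the $j$th particle, and $\mathsf A=\mathsf A_1\cdots\mathsf A_k$. The time derivative of $\langle\Psi_N,\mathsf A\Psi_N\rangle$ is the expectation of $\frac i\hbar[H_N,\mathsf A]$. By Hardy's inequality and~\eqref{eq:kinetic}, the interactions among the first $k$ particles contribute at most
\[
\frac C{N\hbar}\|K(x_1-x_2)\Psi_N\|\leq\frac C{N\hbar^2}=C\hbar.
\]
The other terms are the expectations, for $j\leq k$, of
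\[
\frac i\hbar\Big[\frac{|\opp_j|^2}2+V(x_j)+U(t,x_j)+\frac{N-k}NK(x_j-x_{k+1}),\ \mathsf A_j\Big]\prod_{l\neq j}\mathsf A_l.
\]

We split $K=\Kr+\Ks$ everywhere. Both $\Psi_N$ and $\prod_{l\neq j}\mathsf A_l\Psi_N$ are antisymmetric in the $N-k$ particles $j,k+2,\dots,N$. At fixed $x_{k+1}$, we may thus replace the one-particle operator $\mathsf B=[\Ks(\cdot-x_{k+1}),\Op(a_j)]$ by its average over these particles. On antisymmetric functions, $\|\sum_p\mathsf B_p\|\leq\Tr|\mathsf B|$, as follows from the singular value decomposition. By Lemma~\ref{lem:commutator}, the singular part of the interaction contributes at most
\[
\frac{C\,\hbar^{-2}\tau^{-1/8}}{\hbar\,(N-k)}\leq C\tau^{-1/8}.
\]
The same argument applies to the singular part of $V$, with a nucleus in place of $x_{k+1}$.

The remaining potentials are smooth with bounded derivatives, and $\Op(a)$ is the Weyl quantization of $e^{\hbar\Delta_z/4}a$. By the semiclassical calculus~\cite[Chapter~4]{Zworski}, their commutators and the kinetic one, multiplied by $i/\hbar$, equal the Toeplitz quantizations of the Poisson brackets up to $O_\tau(\hbar)$ in operator norm. Define
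\[
F(g):=\prod_j\int a_j\dd g,\qquad\mathcal L_t^\tau F(g):=\sum_j\cB_t^\tau(a_j,g)\prod_{l\neq j}\int a_l\dd g,
\]
and define $\mathcal L_t$ in the same way from $\cB_t$. With~\eqref{eq:moments}, we have proved that for $t_1\leq t_2\leq T$,
\begin{equation}\label{eq:hierarchy}
\bigg|\Big[\int F\dd\Pi_N(t)\Big]_{t_1}^{t_2}-\int_{t_1}^{t_2}\!\!\int\mathcal L_t^\tau F\dd\Pi_N(t)\dd t\bigg|\leq C\tau^{-1/8}(t_2-t_1)+C_\tau\hbar.
\end{equation}

\step{3. Passage to the limit}
The constants and the functions $F$ span a dense subspace of $C(\cM)$. By~\eqref{eq:hierarchy} with $\tau=1$ and the Arzel\`a-Ascoli argument, every subsequence has a further subsequence along which $\Pi_N(t)\to\Pi(t)$ for all $t\leq T$, with $\Pi$ narrowly continuous. We let $N\to\infty$ in~\eqref{eq:hierarchy} using Remark~\ref{rem:cont}, and then $\tau\to\infty$ using~\eqref{eq:Btau} and~\eqref{eq:Pauli}. This gives
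\[
\frac{\mathrm d}{\mathrm dt}\int F\dd\Pi(t)=\int\mathcal L_tF\dd\Pi(t).
\]
By the assumption on the first two Husimi functions, $\int a\dd g$ has mean $\int af^\init$ and variance zero under $\Pi(0)$. Hence $\Pi(0)=\delta_{f^\init}$.

Embed $\cM_{\fb}$ into $\R^{\mathbb N}$ by $g\mapsto(\int a_ng)_n$, for a sequence of smooth functions dense in $C_c^1(\R^6)$. The image is compact. Consider the bounded Borel components $\cB_t(a_n,g)$, extended by zero outside the image. The last identity is the continuity equation for this field, tested on polynomials. It extends to smooth cylindrical functions by $C^1$ approximation.

By the superposition principle, $\Pi(t)$ is the law at time $t$ of a random continuous curve $g$ in $\cM_{\fb}$ which solves~\eqref{eq:Vlasov} and starts from $f^\init$. By~\eqref{eq:Pauli} and Fubini's theorem, $\int_0^TM_2(g)\dd t$ is almost surely finite. Thus $g$ is a weak solution, and Theorem~\ref{thm:Vlasov} gives $\Pi(t)=\delta_{f(t)}$. The whole sequence therefore converges. By~\eqref{eq:moments}, $f_N^{(k)}(t)\to f(t)^{\otimes k}$ vaguely, and then narrowly because $f(t)$ has mass one.
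\end{proof}

\subsection{Proof of Theorem~\ref{thm:atom}}

\begin{proof}[Proof of Theorem~\ref{thm:atom}]
We first identify the initial limit, along the lines of~\cite{FLS}. Let $\Pi$ be a limit point of $\Pi_N(0)$, which satisfies~\eqref{eq:Pauli}. The kinetic energy is lower semicontinuous. So is the repulsion, as one sees by bounding $K$ below by $\Kr$ and letting $\tau\to\infty$ last. The nuclear attraction converges by~\eqref{eq:kinetic}, since $\|\Ks\|_{L^{5/2}}\to0$ and $\Kr$ vanishes at infinity. Hence, by~\eqref{eq:ground} and the Lieb-Simon theorem,
\[
\int\Big(\int e\,g\dd z+\frac12\int\rho_g\,K*\rho_g\dd x\Big)\,\Pi(\mathrm dg)\leq\cE_{\TF}(\rho^{\TF}).
\]
The expression in parentheses is at least $\cE_{\TF}(\rho_g)$. Equality holds only if, for almost every $x$, $g(x,\cdot)/\fb$ is the indicator of a centered ball. The uniqueness of $\rho^{\TF}$ gives $\Pi=\delta_{f^{\TF}}$. Theorems~\ref{thm:general} and~\ref{thm:Vlasov} thus apply with $f^\init=f^{\TF}$. In particular $f(t)=\fb\,\one_{\Omega_t}$, with $\fb\,|\Omega_t|=1$.

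Let $\gamma=\gamma_N(t)$ and $\mathsf P=\Op(\one_{\Omega_t})$. Both lie between $0$ and $1$ and have trace $N$. Since $f_N^{(1)}(t)\leq\fb$, it converges to $f(t)$ weakly-$*$ in $L^\infty$, and so
\[
\Tr\gamma(1-\mathsf P)=\Tr(1-\gamma)\mathsf P=N-N\int_{\Omega_t}f_N^{(1)}(t)=o(N).
\]
Writing $\gamma-\mathsf P=\gamma(1-\mathsf P)-(1-\gamma)\mathsf P$ and using the Cauchy-Schwarz inequality, we conclude that
\begin{equation}\label{eq:trace}
\Tr|\gamma-\mathsf P|\leq2\sqrt N\,\big(\Tr\gamma(1-\mathsf P)\big)^{1/2}=o(N).
\end{equation}
The normalized density of $\mathsf P$ is $\rho_f(t)*|\varphi_0|^2$. The trace norm controls the $L^1$ distance of the densities, which gives the last statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HF}]
Define $g_N$ by $\int a\,g_N=N^{-1}\Tr(\Op(a)\gamma_N^{\HF})$. By the previous proof, $g_N(0)\to f^{\TF}$. Hardy's inequality bounds the Hilbert-Schmidt norm of $\mathsf X$ by $CN^{-1/2}\hbar^{-1}$, and that of $\gamma_N^{\HF}$ is $N^{1/2}$. The exchange term therefore contributes $O(N^{-1}\hbar^{-2})=O(\hbar)$ to $\frac{\mathrm d}{\mathrm dt}\int a\,g_N$. Lemma~\ref{lem:commutator} and $0\leq\gamma_N^{\HF}\leq1$ give, on bounded time intervals,
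\[
\frac{\mathrm d}{\mathrm dt}\int a\,g_N=\cB_t^\tau(a,g_N)+O(\tau^{-1/8})+O_\tau(\hbar).
\]
By Remark~\ref{rem:cont} and~\eqref{eq:Btau}, every limit point of $g_N$ is a weak solution, hence equals $f$. Thus~\eqref{eq:trace} also holds for $\gamma_N^{\HF}(t)$, and the triangle inequality concludes the proof.
\end{proof}

\appendix

\section{Coordinates for the Kepler problem}

\begin{lem}\label{lem:Kepler}
Fix $\zeta>0$. There are $c_1,C>0$ with the following property. Let $(y_i,\xi_i)$, $i=1,2$, satisfy $y_i\neq0$, set $r=\max_i|y_i|$, and use the notation~\eqref{eq:Kepler}. If $r|e_0|\leq c_1$ at both points, then
\[
\min\Big\{1,\frac{|\delta y|}r+r^{1/2}|\delta\xi|\Big\}\leq C\big(r^{-3/2}|\delta\Theta|+r^{-1/2}|\delta L|+|\delta A|+r|\delta e_0|\big).
\]
\end{lem}

\begin{proof}
By scaling we may take $r=\zeta=1$. Let $\Delta$ be the sum in parentheses, which we may assume small. Write $\varrho=|y|$, and use a bar for the mean of the values at the two points. The identity
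\[
|L|^2+\sigma^2=2\varrho\,(1+e_0\varrho)
\]
shows that $L$ and $\sigma$ are bounded. Taking its difference gives $\delta\varrho=(1+O(c_1))\,\bar\sigma\,\delta\sigma+O(\Delta)$. Therefore
\[
\delta\Theta=\bar\varrho\,\delta\sigma+\bar\sigma\,\delta\varrho-\Big(\bar\sigma^2+\frac{(\delta\sigma)^2}{12}\Big)\delta\sigma
=\Big(\bar\varrho-\frac{(\delta\sigma)^2}{12}+O(c_1)\Big)\delta\sigma+O(\Delta).
\]
Now $(\delta\sigma)^2\leq2(\sigma_1^2+\sigma_2^2)\leq8\bar\varrho+O(c_1)$ and $\bar\varrho\geq1/2$. The coefficient of $\delta\sigma$ is thus at least $1/6-O(c_1)$. For $c_1$ small we get $|\delta\sigma|+|\delta\varrho|\leq C\Delta$, and in particular $\varrho\geq1/2$ at both points. Finally,
\[
(1+2e_0|L|^2)\,y=(|L|^2-\varrho)\,A-\sigma\,A\times L,\qquad\varrho^2\xi=\sigma y+L\times y.
\]
These formulas express $y$ and $\xi$ as Lipschitz functions of $(\varrho,\sigma,L,A,e_0)$ on the range considered.
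\end{proof}

\section{Existence of weak solutions}\label{app:existence}

We recall the standard construction. Let $f^\init$ be saturated. Then $M_2(f^\init)<\infty$ by~\eqref{eq:window}. Replace $K$ by $\Kr$ in~\eqref{eq:Vlasov}, including in $V$. The forces are now bounded and Lipschitz, so there is a global solution $f_\tau$, transported by a volume-preserving flow~\cite{Dobrushin}. It takes values in $\cM_{\fb}$, and its energy is at most $C(1+t)$ uniformly in $\tau$. Since $0\leq\Kr\leq K$ and $\int|V|\rho_g\leq C(1+M_2(g)^{3/5})$ on $\cM_{\fb}$, we have $M_2(f_\tau(t))\leq C(1+t)$.

By~\eqref{eq:Btau}, the functions $t\mapsto\int af_\tau(t)$ are Lipschitz uniformly in $\tau$. Along a subsequence, $f_\tau(t)$ therefore converges weakly-$*$ for every $t$, to a weakly continuous limit $f$ with the same bounds. For $\tau\geq\tau_0$, $\cB^\tau_t(a,f_\tau)$ differs from $\cB^{\tau_0}_t(a,f_\tau)$ by at most $C_a\tau_0^{-1/2}$, and the latter converges to $\cB_t^{\tau_0}(a,f)$ by Remark~\ref{rem:cont}. Letting $\tau_0\to\infty$ shows that $f$ is a weak solution.

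\end{document}
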